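\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{prop}{Proposition}
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{defi}[prop]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\diag}{\operatorname{diag}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\numberwithin{equation}{section}

\title[An optimal interior estimate]{An optimal interior estimate for admissible solutions of Hessian equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the estimate $(-u)\Delta u\leq C$ for $k$-convex solutions of $\sigma_k(D^2u)=f(x,u,Du)$ with zero boundary values, for all $2\leq k\leq n$. No further convexity is assumed, $f$ need only be Dini continuous, and the power of $-u$ is optimal. The same argument gives an interior $C^{1,\alpha}$ estimate when $\sigma_k(D^2u)$ merely lies between two positive constants.
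\end{abstract}

\maketitle

\section{Introduction}

This paper is about interior estimates of Pogorelov type for the problem
\begin{equation}\label{1.1}
\left\{\begin{aligned}
\sigma_k(D^2u)&=f(x,u,Du)&&\text{in }\Omega,\\
u&=0&&\text{on }\partial\Omega,
\end{aligned}\right.
\end{equation}
where $\Omega\subset\R^n$ is a bounded domain, $2\leq k\leq n$ and $f>0$. These are estimates of the form
\begin{equation}\label{1.2}
(-u)^\beta\Delta u\leq C.
\end{equation}

For the Monge--Amp\`ere equation, \eqref{1.2} goes back to Pogorelov \cite{P}. Chou and Wang \cite{CW} proved it for every $k$, with an exponent $\beta>1$, when $f$ does not depend on $Du$. Li, Ren and Wang \cite{LRW} asked whether it survives when $f$ does depend on $Du$. They proved that it does for $k=2$, with a large $\beta$. Building on \cite{GRW}, they also obtained $\beta=1$ for all $k$, provided that $u$ is $(k+1)$-convex.

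Later work rests on concavity inequalities for $\sigma_k$. Zhang \cite{Zhang} treated semiconvex solutions, and Tu \cite{Tu} treated $k=n-1$. Yan \cite{Yan} found an inequality which gives global curvature estimates for $k\geq n/2$. J.~Zhou \cite{Zhou} used it to prove Pogorelov estimates for curvature equations with gradient dependent data in that range; see also B.~Wang \cite{BW}. To our knowledge, the question of \cite{LRW} has remained open for $3\leq k<n/2$, and for $k<n$ the exponent $\beta=1$ was known only under extra convexity. We settle both points.

\begin{theo}\label{theo1}
Let $2\leq k\leq n$, and let $u\in C^2(\Omega)\cap C(\overline\Omega)$ be a $k$-convex solution of \eqref{1.1} with $|u|+|Du|\leq M$. Suppose that on the set $\{(x,u(x),Du(x)):x\in\Omega\}$ we have
\[
0<f\leq M,\qquad |\log f(P)-\log f(Q)|\leq\omega(|P-Q|),
\]
where $\omega:[0,\infty)\to[0,\infty)$ is continuous and nondecreasing, and $\int_0^1\omega(t)\,dt/t<\infty$. Then
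\begin{equation}\label{1.3}
(-u)\Delta u\leq C\quad\text{in }\Omega,
\end{equation}
where $C$ depends only on $n$, $k$, $M$ and $\omega$.
\end{theo}

The hypotheses on $f$ hold, for suitable $M$ and $\omega$, for every positive locally H\"older continuous function on $\overline\Omega\times\R\times\R^n$. The constant does not depend on $\Omega$. We use the usual admissible class of Caffarelli, Nirenberg and Spruck \cite{CNS}.

\begin{defi}
Let $\Gamma_k$ be the set of symmetric matrices $A$ with $\sigma_j(A)>0$ for $1\leq j\leq k$, where $\sigma_j(A)$ is the $j$-th elementary symmetric function of the eigenvalues. A $C^2$ function $u$ is $k$-convex, or admissible, if $D^2u\in\Gamma_k$ at every point.
\end{defi}

Since $|A|\leq\sigma_1(A)$ on $\Gamma_2$, estimate \eqref{1.3} controls the whole Hessian. Its exponent cannot be lowered.

\begin{theo}\label{theo2}
For each $2\leq k\leq n$ there are a bounded domain $\Omega$, a smooth positive function $f$ on $\R^n\times\R\times\R^n$, and a $k$-convex solution $u\in C^\infty(\Omega)\cap C(\overline\Omega)$ of \eqref{1.1} with bounded gradient, such that $(-u)^\beta\Delta u$ is unbounded for every $\beta<1$.
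\end{theo}

When the right hand side has no modulus of continuity, the method still controls the gradient.

\begin{theo}\label{theo3}
Let $2\leq k\leq n$, and let $u\in C^2(\Omega)\cap C(\overline\Omega)$ be $k$-convex, with $u=0$ on $\partial\Omega$ and $|u|+|Du|\leq M$. Suppose that $0<\lambda\leq\sigma_k(D^2u)\leq\Lambda$. Then, for every $0<\alpha<\lambda/\Lambda$,
\begin{equation}\label{1.4}
|Du(x)-Du(y)|\leq C\left(\frac{|x-y|}{\sqrt{u(x)u(y)}}\right)^{\alpha},\qquad x,y\in\Omega,
\end{equation}
where $C$ depends only on $n,k,M,\lambda,\Lambda$ and $\alpha$.
\end{theo}

We recall what is known for rough data. For $k=n$, the interior $C^{2,\alpha}$ and $C^{1,\alpha}$ theories are due to Caffarelli \cite{C1,C2}. For $k=2$, Chen, Zhou and Zhu \cite{CZZ} proved interior $C^{2,\alpha}$ estimates with H\"older data, and He \cite{He} and Lyu \cite{L1} proved interior $C^{1,\alpha}$ estimates with bounded densities. For $3\leq k\leq n-1$ and $f=f(x)$ continuous or H\"older continuous, see Lyu \cite{L2,L3}. The introduction of \cite{L3} also records a $C^{1,\alpha}$ result of Chen, Wang and Wu for convex solutions with bounded density. The rigidity theorem of \cite{LRW} has been extended to admissible solutions by Hu and Jiao \cite{HJ}, so we do not return to it.

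We never differentiate the equation. Instead we apply the maximum principle to a function of three points, which measures the failure of the triangle inequality for $|x-y|/\sqrt{u(x)u(y)}$. Maximum principles in several points are classical; see Korevaar \cite{K} and Ishii and Lions \cite{IL}. Second differences along a group of transformations were used by Bedford and Taylor \cite{BT}. The closest method that we know is that of Hung, Liu and Trudinger \cite{HLT}. They also avoid differentiating the equation, and for $k=2$ they allow $f$ to be Dini continuous in $x$ and Lipschitz in $(u,Du)$. Their positive term $\omega(d)/d-\omega'(d)$, for a concave modulus $\omega$, is the counterpart of $J/d-m$ in \eqref{2.7} below. The particular feature of our test function is that, at a maximum, the three points can be moved normally to the circle through them with no error term. This is what gives every $k$ and the exponent one.

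We need two algebraic lemmas. They rest on the following standard facts \cite{CNS,W}. The set $\Gamma_k$ is a convex cone, and it is the component of $\{\sigma_k>0\}$ which contains the positive definite matrices. The function $\sigma_k^{1/k}$ is concave on $\Gamma_k$. If $A\in\Gamma_k$ and $B\geq A$, then $B\in\Gamma_k$ and $\sigma_k(B)\geq\sigma_k(A)$. The matrix $A'$ obtained by deleting the first row and column of $A\in\Gamma_k$ lies in $\Gamma_{k-1}$. We write $\widehat A=\diag(A_{11},A')$.

\begin{lemm}\label{pinch}
If $A\in\Gamma_k$, then $\widehat A\in\Gamma_k$ and $\sigma_k(\widehat A)\geq\sigma_k(A)$.
\end{lemm}

\begin{proof}
We have $\widehat A=\frac12(A+RAR)$ with $R=\diag(-1,1,\dots,1)$. Now use concavity.
\end{proof}

\begin{lemm}\label{gain}
If $A=\widehat A\in\Gamma_k$ and $t\geq0$, then
\[
\sigma_k(A+te_1\otimes e_1)\geq\sigma_k(A)\left(1+\frac{t}{A_{11}^++\sigma_k(A)^{1/k}}\right).
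\]
\end{lemm}

\begin{proof}
Put $\sigma=\sigma_k(A)$ and $S=\sigma_{k-1}(A')>0$. The left side is $\sigma+tS$, so we must show that $\sigma\leq(A_{11}^++\sigma^{1/k})S$. This is clear if $S\geq\sigma^{(k-1)/k}$. Otherwise we use $\sigma_k(A')\leq S^{k/(k-1)}$. That bound is trivial if $\sigma_k(A')\leq0$, and follows from Maclaurin's inequality if $\sigma_k(A')>0$. It gives $\sigma=A_{11}S+\sigma_k(A')\leq(A_{11}^++\sigma^{1/k})S$.
\end{proof}

Section 2 contains the three point maximum principle, which does not involve the equation. Theorem \ref{theo1} is proved in Section 3, Theorem \ref{theo3} in Section 4, and Theorem \ref{theo2} in Section 5.

\section{A maximum principle for three points}

In this section $\Omega$ is a bounded open set and $u\in C^2(\Omega)\cap C(\overline\Omega)$. We assume that $u<0$ in $\Omega$, $u=0$ on $\partial\Omega$, and $|u|+|Du|\leq M$ with $M\geq1$. The constants $C$, and those implicit in $O(\cdot)$, depend only on $n$ and $M$. Put
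\[
\eta=-u,\qquad v=\sqrt\eta,\qquad \delta(p,q)=\frac{|p-q|}{v_pv_q},\qquad d_0=\frac1{4M},
\]
where $\eta_p=\eta(p)$ and $v_p=v(p)$. Extended by zero, $\eta$ is $M$-Lipschitz on $\R^n$. Hence $|v_p/v_q-v_q/v_p|\leq M\delta(p,q)$, and
\begin{equation}\label{2.1}
v_p/v_q\leq1+M\delta(p,q),\qquad |p-q|\leq M\delta(p,q).
\end{equation}

A \emph{triple} is an ordered set $(x,z,y)$ of distinct points of $\Omega$. To each triple we attach the numbers
\begin{equation}\label{2.2}
a=\delta(x,z),\quad b=\delta(z,y),\quad d=\delta(x,y),\quad J=\frac{d-a-b}{ab}.
\end{equation}
For $p=x,y$ write $p-z=r_pe_p$, with $r_p>0$ and $|e_p|=1$. Since $|x-y|^2=(r_x+r_y)^2-r_xr_y|e_x+e_y|^2$, we have
\begin{equation}\label{2.3}
J=v_z\left(\frac{v_z-v_x}{r_x}+\frac{v_z-v_y}{r_y}\right)-\frac{\eta_z|e_x+e_y|^2}{r_x+r_y+|x-y|}.
\end{equation}

\begin{lemm}\label{basic}
Every triple has $J\leq2M$. If $J>0$ and $d\leq d_0$, then the angle of the triple at $z$ is obtuse. If in addition $|D^2u|\leq H$ in $\Omega$, then
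\begin{equation}\label{2.4}
J\leq C(1+H\eta_z)\,d.
\end{equation}
\end{lemm}

\begin{proof}
We have $v_z(v_z-v_p)\leq(\eta_z-\eta_p)^+\leq Mr_p$. So the first term of \eqref{2.3} is at most $2M$, and $J\leq 2M$.

Let $J>0$ and $d\leq d_0$. Then $a+b<d$, and \eqref{2.1} gives $r_x+r_y\leq2d\eta_z$. By \eqref{2.3}, $|e_x+e_y|^2<4M(r_x+r_y)/\eta_z\leq2$, which says that $e_x\cdot e_y<0$.

On the ball of radius $2d\eta_z$ about $z$ we have $\eta\geq\eta_z/2$. Thus this ball lies in $\Omega$, and $v_z|D^2v|\leq C(H+1/\eta_z)$ there. Taylor's formula in \eqref{2.3} gives
\[
J\leq\frac M2|e_x+e_y|-\frac{\eta_z|e_x+e_y|^2}{2(r_x+r_y)}+C\Big(H+\frac1{\eta_z}\Big)(r_x+r_y).
\]
The first two terms together are at most $C(r_x+r_y)/\eta_z$, and \eqref{2.4} follows.
\end{proof}

Let $\rho$ be a continuous nondecreasing function on $[0,\infty)$ with $\rho(0)>0$. Define
\begin{equation}\label{2.5}
h(t)=t\exp\left(-\int_t^{2M}\frac{\rho(s)}s\,ds\right),\qquad t>0.
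\end{equation}
Then $h'(t)=(1+\rho(t))h(t)/t$, so $h$ is increasing and convex. On $(0,2M]$ we have $h(t)\leq t$ and $h'(t)\leq1+\rho(2M)$. Also $h(t)/t\to0$ as $t\to0$. Our test function is $h(J)/d$, on the set of triples with $J>0$.

\begin{lemm}\label{attain}
Suppose that $D^2u$ is bounded in $\Omega$. Then $K=\sup_{J>0}h(J)/d$ is finite. There is $C_0=C_0(n,M)$ such that, if $K>C_0$, the supremum is attained at a triple.
\end{lemm}

\begin{proof}
We have $h(J)/d\leq2M/d_0$ if $d\geq d_0$, and $h(J)/d\leq C(1+H\eta_z)$ if $d\leq d_0$. So $K<\infty$. Suppose that $K>C_0=\max\{2M/d_0,C\}$, and take a maximizing sequence $(x_j,z_j,y_j)$. For large $j$ we have $d_j<d_0$, and $\eta(z_j)$ is bounded away from zero. By \eqref{2.1}, all three points stay in a compact subset of $\Omega$.

The numbers $d_j$ are also bounded away from zero. Otherwise \eqref{2.4} would give $J_j\to0$, and then $h(J_j)/d_j=(h(J_j)/J_j)(J_j/d_j)\to0$, along a subsequence. So we may assume that the points converge to $x,z,y\in\Omega$ with $x\neq y$, and that $J_j\to J>0$, where $h(J)=K\delta(x,y)$. By symmetry, it remains only to exclude $z=x$.

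Suppose that $z=x$. We may assume that $(z_j-x_j)/|z_j-x_j|\to e$. Let $\chi=\delta(\cdot,y)$, which is $C^2$ near $x$. Passing to the limit in $Jb=(d-b)/a-1$, we get
\[
J\chi(x)=-\eta_x\chi_e(x)-1 .
\]
Thus $c=-\chi_e(x)/\chi(x)>0$. Now consider the triple $(x-se,x+se,y)$ for small $s>0$. It has
\[
a_s=\frac{2s}{\eta_x}(1+o(s)),\qquad d_s-b_s=-2s\chi_e(x)+o(s^2),
\]
so that $J_sb_s=J\chi(x)+o(s)$. Moreover
\[
b_s=\chi(x)(1-cs+o(s)),\qquad d_s=\chi(x)(1+cs+o(s)).
\]
Hence $J_s=J(1+cs+o(s))$, and
\[
h(J_s)/d_s=K\big(1+c\rho(J)s+o(s)\big)>K
\]
for small $s$. This is a contradiction.
\end{proof}

The next proposition is the heart of the paper. We write
\[
U(p)=(p,u(p),Du(p)).
\]

\begin{prop}\label{three}
Let $m\geq1$ be a constant. Suppose that the function $J-md$ has a local maximum at a triple $(x,z,y)$ with $d\leq d_0$ and $md\leq J$. Then
\begin{equation}\label{2.6}
|U(x)-U(z)|\leq C_1J,\qquad |U(y)-U(z)|\leq C_1J,
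\end{equation}
where $C_1=C_1(n,M)$. Moreover, there are numbers $\theta_x,\theta_y>0$ with $\theta_x+\theta_y=1+O(d)$, and orthonormal frames at $x,y,z$, with the following property. If $X,Y,Z$ are the matrices of $D^2u$ in these frames and $A=\theta_x\widehat X+\theta_y\widehat Y$, then
\begin{equation}\label{2.7}
A_{11}\leq\frac{4m+C}{\eta_z},\qquad Z\geq A+\frac{4(J/d-m)-CJ}{\eta_z}\,e_1\otimes e_1 .
\end{equation}
\end{prop}

\begin{proof}
We use repeatedly that
\[
a+b<d,\qquad d\leq md\leq J\leq2M,\qquad Jd\leq\tfrac12,
\]
and that the ratios of $\eta_x,\eta_y,\eta_z$ are $1+O(d)$. Let $\tilde a,\tilde b,\tilde d$ be the quantities \eqref{2.2} of a nearby triple. By assumption, the function
\[
\Phi=\tilde d-\tilde a-\tilde b-\tilde a\tilde b\,\big(J+m(\tilde d-d)\big)
\]
has the local maximum $0$ at $(x,z,y)$. Its derivatives with respect to $\tilde a,\tilde b,\tilde d$ at this triple are
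\begin{gather*}
\Phi_a=-(1+Jb),\qquad\Phi_b=-(1+Ja),\qquad\Phi_d=1-mab,\\
\Phi_{ab}=-J,\qquad\Phi_{ad}=-mb,\qquad\Phi_{bd}=-ma,\qquad \Phi_{aa}=\Phi_{bb}=\Phi_{dd}=0 .
\end{gather*}
Using $d=a+b+Jab$, we define and compute
\begin{align*}
\mu_x&=a\Phi_a+d\Phi_d=b(1-mad)>0,\\
\mu_y&=b\Phi_b+d\Phi_d=a(1-mbd)>0,\\
\mu_z&=a\Phi_a+b\Phi_b=-(d+Jab)<0 .
\end{align*}
If the Euclidean distances are held fixed, then $\partial\Phi/\partial\eta_p=-\mu_p/(2\eta_p)$. Set
\[
\theta_p=\frac{\mu_p\eta_z}{|\mu_z|\eta_p},\qquad p=x,y.
\]
Since $\mu_x+\mu_y=a+b-2mabd$ and $|\mu_z|=a+b+2Jab$, we have $\theta_x+\theta_y=1+O(d)$. Translating the three points together, we find
\begin{equation}\label{2.8}
Du(z)=\theta_xDu(x)+\theta_yDu(y).
\end{equation}

Let $\gamma$ be the circle or line through the three points, and let $\kappa\geq0$ be its curvature. By Lemma \ref{basic} we can parametrize $\gamma$ by arclength so that the points have parameters $s_x<s_z<s_y$, with $\kappa(s_y-s_x)<\pi$. Choose an orthonormal frame $(T,N,E_3,\dots,E_n)$ along $\gamma$ such that $T=\gamma_s$, $T_s=\kappa N$, $N_s=-\kappa T$, and the $E_j$ are constant. These are the frames of the statement. An arc of length $t$ has a chord of length
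\[
S(t)=\frac2\kappa\sin\frac{\kappa t}2\qquad(S(t)=t\text{ if }\kappa=0).
\]

\medskip\noindent
\emph{Step 1. Moving one point normally to $\gamma$.}
For distinct $p,q\in\gamma$ we have $(p-q)\cdot N(p)=-\frac\kappa2|p-q|^2$. So the normal part of the gradient of $\log\delta(\cdot,q)$ at $p$ is $\frac12(D^\perp u(p)/\eta_p-\kappa N(p))$, which does not depend on $q$. The normal part of the gradient of $\Phi$ with respect to $p\in\{x,y,z\}$ is $\mu_p$ times this vector. It vanishes, and therefore
\begin{equation}\label{2.9}
Du=u_TT+\kappa\eta N\qquad\text{at }x,y,z.
\end{equation}
In particular $\kappa\eta\leq M$ at these points, and $\kappa|x-y|\leq Md$.

\medskip\noindent
\emph{Step 2. Derivatives along $\gamma$.}
Let a dot denote $\eta\,\partial_s$. Fix one point $q$ of the triple. Near either of the other two points, put $c(s)=|\gamma(s)-q|$ and $\phi(s)=\delta(\gamma(s),q)=c/(v\,v_q)$. Since $c_{ss}=-\kappa^2c/4$,
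\begin{equation}\label{2.10}
\dot\phi=\frac{c_sv-cv_s}{v_q}=c_s\frac v{v_q}+\frac12u_T\phi,\qquad
\ddot\phi=-v^3\Big(v_{ss}+\frac{\kappa^2}4v\Big)\phi .
\end{equation}
At the points of the triple, \eqref{2.9} gives $\eta_{ss}=-D^2u(T,T)-\kappa^2\eta$ and $|Du|^2=u_T^2+\kappa^2\eta^2$. At these points the second formula therefore becomes
\begin{equation}\label{2.11}
\ddot\phi=\tfrac12W\phi,\qquad W=\eta\,D^2u(T,T)+\tfrac12|Du|^2 .
\end{equation}
The first formula in \eqref{2.10} and the addition formula for the sine give
\begin{equation}\label{2.12}
\dot b\,d-b\,\dot d=a\ \text{ when $y$ moves},\qquad \dot a\,b-a\,\dot b=d\ \text{ when $z$ moves}.
\end{equation}

\medskip\noindent
\emph{Step 3. Moving an end point along $\gamma$.}
Move $y$ alone. The condition $\dot\Phi=0$ reads $(1-mab)\dot d=(1+Ja)\dot b$. Together with \eqref{2.12}, it gives
\[
\dot d=\frac{1+Ja}{1-mbd}=1+O(Jd),\qquad\dot b=\frac{1-mab}{1-mbd}=1+O(Jd).
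\]
By \eqref{2.11}, $0\geq\ddot\Phi=\frac12\mu_yW(y)-2ma\,\dot b\,\dot d$. Hence $W(y)\leq4m(1+CJd)$. The same holds at $x$, by symmetry. Since $mJd\leq2MJ$, we obtain
\begin{equation}\label{2.13}
W(x),\ W(y)\leq4m+CJ .
\end{equation}

Next apply \eqref{2.10} at $y$, with $q=x$. Here $c_s=(1-\kappa^2|x-y|^2/4)^{1/2}=1+O(d^2)$, so
\[
u_T(y)=\frac2d\Big(1-\frac{v_y}{v_x}\Big)+O(J)=\frac{2v_y}{v_x+v_y}\,\frac{u(y)-u(x)}{|x-y|}+O(J).
\]
Thus $u_T(y)=(u(y)-u(x))/|x-y|+O(J)$. Exchanging $x$ and $y$ and reversing $\gamma$, we get the same expression for $u_T(x)$. We also have
\[
|T(x)-T(y)|=|N(x)-N(y)|=\kappa|x-y|\leq Md,\qquad\kappa|\eta_x-\eta_y|\leq M^2d.
\]
So \eqref{2.9} gives $|Du(x)-Du(y)|\leq CJ$. Now \eqref{2.6} follows from \eqref{2.8} and \eqref{2.1}.

By \eqref{2.13} and \eqref{2.6}, both $\eta_xX_{11}$ and $\eta_yY_{11}$ are at most $4m-\frac12|Du(z)|^2+CJ$. Since $\theta_x\eta_z/\eta_x+\theta_y\eta_z/\eta_y=1+O(d)$ and $md\leq J$, we conclude that
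\begin{equation}\label{2.14}
\eta_zA_{11}\leq4m-\tfrac12|Du(z)|^2+CJ .
\end{equation}
This proves the first inequality in \eqref{2.7}.

\medskip\noindent
\emph{Step 4. Moving the middle point along $\gamma$.}
Move $z$ alone. The condition $\dot\Phi=0$ reads $(1+Jb)\dot a+(1+Ja)\dot b=0$. Together with \eqref{2.12}, it gives
\[
\dot a=\frac{(1+Ja)d}{|\mu_z|},\qquad\dot b=-\frac{(1+Jb)d}{|\mu_z|}.
\]
Note that $(1+Ja)(1+Jb)=1+Jd$. Hence
\begin{equation}\label{2.15}
\ddot\Phi=\tfrac12\mu_zW(z)-2J\dot a\dot b=-\frac{|\mu_z|}2\big(W(z)-W_*\big),\qquad W_*=\frac{4Jd^2(1+Jd)}{(d+Jab)^3}.
\end{equation}
We have $ab\leq d^2/4$, and $(1+t/4)^3\leq1+t$ for $0\leq t\leq1$. Therefore
\begin{equation}\label{2.16}
W_*\geq4J/d .
\end{equation}

\medskip\noindent
\emph{Step 5. Moving the three points together.}
For small $\xi=(\xi_2,\dots,\xi_n)$, put
\[
\Psi(s,\xi)=\gamma(s)+\xi_2N(s)+\sum_{j\geq3}\xi_jE_j,\qquad V(s,\xi)=\frac{\eta(\Psi(s,\xi))}{1-\kappa\xi_2}.
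\]
Then $|\Psi(s,\xi)-\Psi(s',\xi)|=(1-\kappa\xi_2)S(|s-s'|)$, so that
\begin{equation}\label{2.17}
\delta\big(\Psi(s,\xi),\Psi(s',\xi)\big)=\frac{S(|s-s'|)}{\sqrt{V(s,\xi)V(s',\xi)}} .
\end{equation}
Differentiate $(1-\kappa\xi_2)V=\eta\circ\Psi$ at $(s_p,0)$ and use \eqref{2.9}. For $i,j\geq2$ we get
\begin{equation}\label{2.18}
V_{\xi_j}=0,\qquad V_{\xi_i\xi_j}=-u_{ij}(p),\qquad V_{s\xi_j}=-u_{1j}(p),
\end{equation}
where the components of $D^2u(p)$ are taken in the frame at $p$. In the last formula, the term $-\kappa V_s$ which appears on the left for $j=2$ cancels the term $D\eta\cdot N_s$ on the right.

Let $F(t,\xi)$ be the value of $\Phi$ at the triple
\[
\big(\Psi(s_x,\xi),\ \Psi(s_z+t,\xi),\ \Psi(s_y,\xi)\big).
\]
By \eqref{2.17}, $F$ depends on $\xi$ only through the three values of $V$. At the origin, its derivatives with respect to these values are $-\mu_p/(2\eta_p)$. So \eqref{2.18} gives, at the origin,
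\[
F_{\xi_i\xi_j}=-\frac{|\mu_z|}{2\eta_z}\big(Z_{ij}-\theta_xX_{ij}-\theta_yY_{ij}\big),\qquad F_{t\xi_j}=-\frac{|\mu_z|}{2\eta_z}Z_{1j}.
\]
Since $F_t=0$ there, $F_{tt}=\ddot\Phi/\eta_z^2$, and \eqref{2.15} gives
\[
F_{tt}=-\frac{|\mu_z|}{2\eta_z}\left(Z_{11}-\frac{W_*-\frac12|Du(z)|^2}{\eta_z}\right).
\]
The Hessian of $F$ at the origin is nonpositive. This says exactly that
\[
Z\geq\diag\left(\frac{W_*-\frac12|Du(z)|^2}{\eta_z},\ A'\right).
\]
With \eqref{2.14} and \eqref{2.16}, we obtain the second inequality in \eqref{2.7}.
\end{proof}

\section{An interior $C^2$ estimate for $k$-convex solutions}

We now bring in the equation. Let $u$ be as in Section 2 and also $k$-convex, and suppose that $g=\sigma_k(D^2u)\leq M$. In Theorems \ref{theo1} and \ref{theo3} we have $u<0$ in $\Omega$, because $\Delta u>0$. After enlarging $M$, both theorems fall under this setting.

\begin{prop}\label{main}
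Let $\rho$ and $h$ be as in \eqref{2.5}, and let $\varepsilon>0$. Suppose that
\begin{equation}\label{3.1}
(1+\varepsilon)\left(\frac{g(q)}{g(p)}-1\right)+\varepsilon t\leq\rho(t)
\end{equation}
whenever $0<t\leq2M$ and $|U(p)-U(q)|\leq C_1t$. Then every triple with $J>0$ satisfies
\[
h(J)\leq K_0d,
\]
where $K_0$ depends only on $n,k,M,\varepsilon$ and an upper bound for $\rho(2M)$.
\end{prop}

\begin{proof}
We may replace $u$ by $u+\tau$ on $\{u<-\tau\}$ and let $\tau\downarrow0$ at the end, since this preserves all the hypotheses. So we assume that $D^2u$ is bounded. Let $K$ be as in Lemma \ref{attain}. We suppose that $K$ is large, in terms of the stated quantities, and derive a contradiction.

The value $K$ is attained at a triple $(x,z,y)$, and there $d\leq2M/K$. Put $m=K/h'(J)$. Then
\begin{equation}\label{3.2}
m\geq\frac K{1+\rho(2M)},\qquad\frac Jd=(1+\rho(J))\,m .
\end{equation}
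Thus $m$ is large and $d$ is small. For nearby triples, the convexity of $h$ gives
\[
h(J)+h'(J)(\tilde J-J)\leq h(\tilde J)\leq K\tilde d,
\]
that is, $\tilde J-m\tilde d\leq J-md$. So Proposition \ref{three} applies.

Let $R=\max\{1,\,g(z)/g(x),\,g(z)/g(y)\}$. By \eqref{2.6} and \eqref{3.1}, including the case $p=q$,
\begin{equation}\label{3.3}
(1+\varepsilon)(R-1)+\varepsilon J\leq\rho(J).
\end{equation}
In particular $R\leq1+\rho(2M)$ and $\rho(J)\geq\varepsilon J$. By \eqref{2.7} and \eqref{3.2},
\[
Z\geq A+t_0\,e_1\otimes e_1,\qquad t_0=\frac{4m\rho(J)-CJ}{\eta_z},
\]
and $t_0>0$ because $m$ is large. Lemma \ref{pinch} and the concavity of $\sigma_k^{1/k}$ show that $A\in\Gamma_k$ and
\[
\sigma_k(A)\geq(\theta_x+\theta_y)^k\min\{g(x),g(y)\}\geq\frac{g(z)}{(1+Cd)R}.
\]
Here and below $C$ may also depend on $k$. On the other hand $\sigma_k(A)\leq\sigma_k(Z)=g(z)\leq M$. Since $\eta_z\leq M$, it follows from \eqref{2.7} that $A_{11}^++\sigma_k(A)^{1/k}\leq(4m+C)/\eta_z$. Lemma \ref{gain} now yields
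\[
(1+Cd)R\geq\frac{\sigma_k(Z)}{\sigma_k(A)}\geq1+\frac{4m\rho(J)-CJ}{4m+C}.
\]
Since $d\leq J/m$, this implies
\[
\rho(J)\leq\Big(1+\frac Cm\Big)(R-1)+\frac{CR}m\,J .
\]
For large $m$, this contradicts \eqref{3.3}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo1}]
For $0<\nu<1$, take $\varepsilon=1$ and
\[
\rho(t)=\rho_0(t)+\nu,\qquad\rho_0(t)=2\big(e^{\omega(C_1t)}-1\big)+t .
\]
Then \eqref{3.1} holds. The integral $I=\int_0^{2M}\rho_0(t)\,dt/t$ is finite, by the assumption on $\omega$. Proposition \ref{main} gives
\[
e^{-I}J\,(J/2M)^\nu\leq h(J)\leq K_0d\qquad\text{whenever }J>0,
\]
with $K_0$ independent of $\nu$. Letting $\nu\to0$, we find that $J\leq e^IK_0d$ for every triple.

Fix $z\in\Omega$ and a unit vector $e$, and consider the triple $(z-se,z,z+se)$. By \eqref{2.3}, as $s\to0$,
\[
\frac Jd\longrightarrow-\frac12v^3v_{ee}(z)=\frac14\Big(-u\,u_{ee}+\frac12u_e^2\Big)(z).
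\]
Hence $(-u)u_{ee}\leq4e^IK_0$. Summing over an orthonormal basis gives \eqref{1.3}.
\end{proof}

\section{An interior $C^{1,\alpha}$ estimate for bounded right hand sides}

We now prove Theorem \ref{theo3}. Constants may depend on all the quantities listed there.

Take $\rho\equiv1/\alpha-1$. Since $\rho>\Lambda/\lambda-1$, condition \eqref{3.1} holds for a small $\varepsilon$. Here $h(t)$ is a constant multiple of $t^{1/\alpha}$, so Proposition \ref{main} gives
\begin{equation}\label{4.1}
J\leq Cd^\alpha\qquad\text{for every triple}.
\end{equation}

Let $z,y\in\Omega$ be distinct, and write $y=z+re$ with $r>0$ and $|e|=1$. Consider the triple $(z-se,z,y)$ for small $s>0$. Since $2v_z(v_z-v_p)\geq\eta_z-\eta_p$, formula \eqref{2.3} shows that
\[
2J\geq\frac{u(z-se)-u(z)}s+\frac{u(y)-u(z)}r .
\]
Let $\ell_z$ be the affine function tangent to $u$ at $z$. Letting $s\to0$ and using \eqref{4.1}, we obtain
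\begin{equation}\label{4.2}
u(y)-\ell_z(y)\leq C|y-z|\,\delta(z,y)^\alpha\qquad\text{for all }y,z\in\Omega.
\end{equation}

Subharmonicity converts this one sided bound into \eqref{1.4}. Fix distinct $x,y\in\Omega$, and put $r=|x-y|$ and $d=\delta(x,y)$. We may assume that $d\leq1/(12M)$, since otherwise \eqref{1.4} follows from $|Du|\leq M$. By \eqref{2.1}, $3r\leq\eta_x/(2M)$. Thus $B_{3r}(x)\subset\Omega$, and $\eta_x/2\leq\eta\leq2\eta_x$ on this ball.

For $p=x,y$, inequality \eqref{4.2} gives $u-\ell_p\leq Crd^\alpha$ in $B_{2r}(p)$. The mean of $u-\ell_p$ over $B_{2r}(p)$ is nonnegative, because $u$ is subharmonic. Hence the mean of $|u-\ell_p|$ over $B_{2r}(p)$ is at most $2Crd^\alpha$. Both balls contain $B_r(x)$, so
\[
r\,|Du(x)-Du(y)|\leq\frac{C(n)}{|B_r|}\int_{B_r(x)}|\ell_x-\ell_y|\leq Crd^\alpha .
\]
This proves Theorem \ref{theo3}. \qed

\section{An example for the exponent}

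Finally we prove Theorem \ref{theo2}. Write $x=(s,t,y,w)\in\R\times\R\times\R^{k-2}\times\R^{n-k}$. For a small $\varepsilon>0$ and for $t>0$, set
\[
u=\frac{s^2}t+\varphi,\qquad\varphi=t^3-t+|y|^2+\varepsilon^2t\big(1+(k-2)\varepsilon^2t\big)|w|^2 .
\]
Let $\Omega=\{t>0,\ u<0\}$. In $\Omega$ we have $|s|<t<1$, $|y|<1$, $\varepsilon|w|<1$ and $|u|<t$. So $\Omega$ is bounded, $Du$ is bounded, and $u$ extends continuously by zero to $\partial\Omega$. Each point of $\Omega$ is joined to the axis $\{(0,t,0,0):0<t<1\}$ by a segment in $\Omega$. In particular, $\Omega$ is connected.

Put $q=s/t=u_s/2$. The Hessian of $s^2/t$ is $\frac2t(e_s-qe_t)\otimes(e_s-qe_t)$. Let $H$ be the Hessian of $\varphi$ in $(t,y,w)$, and let $H_0$ be its Hessian in $(y,w)$. Then
\begin{equation}\label{5.1}
\sigma_k(D^2u)=\sigma_k(H)+\frac2t\big(\sigma_{k-1}(H)+q^2\sigma_{k-1}(H_0)\big).
\end{equation}
The entries of $H$ are polynomials in $t$, $\bar w=\varepsilon w$ and $\varepsilon$.

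At $t=0$ we have $H_0=\diag(2I_{k-2},0)$, so $\sigma_{k-1}(H_0)=0$. Also at $t=0$, the $(t,w)$ block of $H$ has rank at most two, with $\sigma_1=2(k-2)\varepsilon^4|w|^2$ and $\sigma_2=-4\varepsilon^4|w|^2$. Therefore
\[
\sigma_{k-1}(H)\big|_{t=0}=2^{k-2}\cdot2(k-2)\varepsilon^4|w|^2-(k-2)2^{k-3}\cdot4\varepsilon^4|w|^2=0 .
\]
Hence \eqref{5.1} is a polynomial $P(q,t,\bar w,\varepsilon)$.

Setting $\varepsilon=0$ with $\bar w$ fixed gives $H=\diag(6t,2I_{k-2},0)$, so $P(q,t,\bar w,0)=3\cdot2^k$. Fix $\varepsilon$ so small that $P\geq2^k$ on the compact set $|q|,|t|,|\bar w|\leq1$. Then $u$ solves \eqref{1.1} with a smooth positive function $f$, equal to $P(u_s/2,t,\varepsilon w,\varepsilon)$ on that set.

On the axis, $D^2u$ is positive definite. Since $\Omega$ is connected and $\sigma_k(D^2u)>0$, the function $u$ is $k$-convex in $\Omega$. On the axis we also have $-u=t(1-t^2)$ and $\Delta u\geq2/t$. Thus $(-u)^\beta\Delta u\to\infty$ as $t\to0$, for every $\beta<1$. \qed

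\end{document}
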